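\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Scal}{\operatorname{Scal}}

\title{New Zoll metrics on higher-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct explicit real-analytic metrics on every sphere $S^n$, $n\geq 3$, which have all geodesics closed and no isometries except the identity. The new family depends on a curve of quadratic forms and on an odd function. It contains both conformally flat and non-conformally flat metrics, and its generic member has no non-trivial integrals polynomial in momenta.
\end{abstract}

\maketitle

\section{Introduction}

In 1903 Zoll \cite{Zoll} discovered that the round sphere is not the only surface whose geodesics are all simple closed curves of the same length. Metrics with this property now carry his name. In the form due to Funk \cite{Funk}, the examples of revolution are
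\begin{equation}
\label{zoll}
g=(1+H(\cos\theta))^2d\theta^2+\sin^2\theta\,d\varphi^2,
\end{equation}
where $H$ is an odd function with $|H|<1$ and $H(1)=0$.

In dimension two the symmetry is inessential. Funk showed that the first variation of the conformal factor in a Zoll deformation of the round metric is odd, if the length of geodesics is kept fixed. Guillemin \cite{Gu} proved that every odd function occurs. In particular, there are Zoll metrics on $S^2$ with trivial isometry group \cite[Corollary 4.71]{Besse}. A twistor description of Zoll surfaces was found by LeBrun and Mason \cite{LM}, and explicit examples on $S^2$ without continuous symmetries have been announced in lectures by Bryant.

For $n\geq 3$ the problem is overdetermined. Weinstein observed that one can replace $d\varphi^2$ in (\ref{zoll}) by the round metric of $S^{n-1}$ \cite[Proposition 4.41]{Besse}. The resulting Zoll metrics on $S^n$ are $O(n)$-invariant and conformally flat. On the other hand, Kiyohara \cite{K1} found a second order obstruction, so Guillemin's theorem does not extend to $S^n$. Its analogue for minimal hypersurfaces does hold, as was shown by Ambrozio, Marques and Neves \cite{AMN}. For geodesics very little is known about the possible deformations (see the recent accounts in \cite{AG,Gj}).

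Some further $C^\infty$ examples are available. One can perform Weinstein's modification in several disjoint bands with different axes, leaving the metric round between them. There are also Kiyohara's examples among the Liouville manifolds \cite{K2}, which have $n$ quadratic integrals. As far as we know, however, Weinstein's metrics are the only real-analytic examples found for $n\geq 3$, and the following problem has remained open.

\medskip
\noindent{\it Are there other real-analytic Zoll metrics on $S^n$, $n\geq 3$? Must such a metric have a symmetry, or be conformally flat?}
\medskip

We solve this problem by an explicit formula. Take distinct positive numbers $a_0,\dots,a_n$ and consider on the unit sphere in $\mathbb R^{n+1}$ the functions
$$
B(q)=a_0q_0^2+\dots+a_nq_n^2,\qquad s(q)=\frac{q_0+\dots+q_n}{\sqrt{(n+1)B(q)}}.
$$
For all small $\varepsilon\neq0$ the metric
\begin{equation}
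\label{example}
g=|dq|^2+\left(2\varepsilon sB+\varepsilon^2s^2B^2|\nabla s|^2\right)ds\otimes ds
\end{equation}
{\it is Zoll, has trivial isometry group and is not conformally flat}.

The metric (\ref{example}) belongs to an infinite-dimensional family (Theorems \ref{closed} and \ref{asym}). This family also contains analytic conformal deformations of the round metric without symmetries, so Guillemin's conclusion holds in all dimensions for a new class of odd functions (Theorem \ref{conf}). In contrast to the metrics of revolution and the Liouville metrics, its generic analytic member has no polynomial integrals besides the polynomials in the Hamiltonian (Theorem \ref{noint}).

One ingredient of our construction appears in the two-centre system of Veselov and Ye \cite{VY}. Its potential is $-\mu/(\sqrt{u_2}-\sqrt{u_1})$, where $u_1\leq u_2$ are the elliptic coordinates on $S^2$. The root $\sqrt{u_1}$ continues analytically across the equator as an {\it odd} function. It thus distinguishes the two antipodal ovals of a spherical conic, and this is why only two of the four foci become centres. We use such an odd square root to deform the metric and, as in \cite{VY}, describe the motion in terms of the angular momentum. The new observation is that the geodesics then close up because of a hidden reflection, for which the quadrics need not be confocal. Giving up confocality allows us to remove both the focal singularities and the symmetries.

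\section{New metrics}

Let $g_0$ be the round metric on the unit sphere $S^n\subset\mathbb R^{n+1}$, $n\geq2$. Norms and gradients refer to $g_0$. Fix a unit vector $e$, put $\ell(q)=(e,q)$ and let $\Sigma$ be the equator $\ell=0$. We use the same letter for a symmetric matrix and for its bilinear and quadratic forms, so that $B(q)=B(q,q)=(Bq,q)$.

The elliptic coordinate $u_1$ in \cite{VY} is the smaller root of an equation of the form
$$
q_3^2=\frac{u}{a_1-u}\,q_1^2+\frac{u}{a_2-u}\,q_2^2 .
$$
The right-hand side is a quadratic form which vanishes at $u=0$ and grows with $u$. Our quadratic forms share these two properties. Let $C_u$, $0\leq u\leq T$, be any smooth curve of quadratic forms on $\mathbb R^{n+1}$ such that
\begin{equation}
\label{C}
C_0=0,\qquad C'_u>0,\qquad C_T>\ell^2,
\end{equation}
where $C'_u=dC_u/du$ and the inequalities mean positive definiteness. For every $q\in S^n$ the equation
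$$
\ell(q)^2=C_u(q)
$$
has a unique root $u=u(q)\in[0,T)$, which we call the {\it generalised elliptic coordinate}. Define
$$
s(q)=\operatorname{sign}\ell(q)\,\sqrt{u(q)},\qquad \beta(q)=C'_{u(q)}(q)>0.
$$

Write $C_u=uB_u$, where $B_u=\int_0^1C'_{tu}\,dt>0$. Then $s(q)$ is the unique solution of
\begin{equation}
\label{s}
s\sqrt{B_{s^2}(q)}=\ell(q).
\end{equation}
The derivative of the left-hand side in $s$ is $\beta/\sqrt{B_u(q)}>0$. Hence $s$ is a smooth odd function on the whole sphere, analytic if $C$ is analytic. Differentiating (\ref{s}), we get
\begin{equation}
\label{grad}
\beta\,\nabla s=\sqrt{B_u(q)}\,e-sB_uq .
\end{equation}
If this vector vanishes, then $u>0$ and $C_uq=\ell(q)e$, so $(C_u^{-1}e,e)=1$. Since $(C_u^{-1}e,e)$ strictly decreases with $u$, the function $s$ has only two critical points.

Now take a smooth odd function $h(s)$. We call the pair $(C,h)$ {\it admissible} if (\ref{C}) holds and
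$$
\lambda:=1+h(s)\,\beta\,|\nabla s|^2>0\quad\text{on } S^n,
$$
which is the case for all small $h$. Let $P$ be the operator on $TS^n$ which stretches the normals to the level sets of $s$ by the factor $\lambda$:
$$
P\xi=\xi+h(s)\,\beta\,ds(\xi)\,\nabla s.
$$
The new metric is $g(\xi,\xi)=|P\xi|^2$, that is
\begin{equation}
\label{g}
g=g_0+\left(2h\beta+h^2\beta^2|\nabla s|^2\right)ds\otimes ds .
\end{equation}
It is analytic when $C$ and $h$ are analytic.

\begin{theorem}
\label{closed}
For every admissible pair $(C,h)$ all geodesics of the metric {\rm(\ref{g})} are closed, have least period $2\pi$ and meet the equator $\Sigma$, which is totally geodesic. If $C$ is fixed and $h$ is sufficiently small in the $C^2$ norm, then the geodesics are also simple, so $g$ is a Zoll metric.
\end{theorem}

For $C_u=u|q|^2$ we have $s=\ell$, $\beta=1$, and we recover Weinstein's metrics with $H(s)=(1-s^2)h(s)$. The example (\ref{example}) corresponds to $C_u=uB$, $h=\varepsilon s$ and $e=(1,\dots,1)/\sqrt{n+1}$.

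\section{Geodesics and the generalised elliptic coordinate}

In this section we prove Theorem \ref{closed}. Consider the manifold
$$
Y=\{(q,v):\ |q|=|v|=1,\ (q,v)=0\}.
$$
The angular momentum $M=q\wedge v$ maps $Y$ onto the Grassmannian $\mathcal G$ of oriented 2-planes, which is a coadjoint orbit of $SO(n+1)$. The differential of the form $\alpha_0=(v,dq)$ is the pull-back of the standard symplectic form $\omega$ on $\mathcal G$. For a function $F$ on $\mathcal G$ we define the vector field $X_F$ by $\omega(X_F,\cdot)=dF$.

The unit covectors of $g$ are exactly the covectors $(v,P\,\cdot\,)$ with $(q,v)\in Y$. Thus the geodesic flow of $g$ is the Reeb flow on $Y$ of the contact form
\begin{equation}
\label{alpha}
\alpha=\alpha_0+h(s)\,w\,ds,
\end{equation}
where, by (\ref{grad}),
$$
w:=\beta\,ds(v)=\sqrt{B_u(q)}\,\ell(v)-sB_u(q,v).
$$
The velocity of the geodesic is $P^{-1}v$. Since $ds\circ P=\lambda\,ds$, we have
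\begin{equation}
\label{sdot}
\frac{ds}{dt}=\frac{w}{\beta\lambda},
\end{equation}
where $t$ is the arc length.

For a fixed value of $u$ the expressions
$$
K=B_u\big(\ell(v)q-\ell(q)v\big),\qquad E=B_u(q)B_u(v)-B_u(q,v)^2
$$
depend only on $M$, so they are smooth functions of $(u,M)\in[0,T]\times\mathcal G$. We have $E>0$, and $K>0$ unless $M\subset e^\perp$. Expanding $w^2$ and using (\ref{s}), we obtain the main identity
\begin{equation}
\label{main}
w^2=Q(s^2,M),\qquad Q(u,M):=K-uE .
\end{equation}
Here $-uQ$ is the determinant of the restriction of $\ell^2-C_u$ to the plane $M$. The identity is a form of the classical fact behind the Joachimsthal integral of the billiard in a quadric (see e.g. \cite{Tab}).

Let $Y^*\subset Y$ be the set where $M\not\subset e^\perp$. Its complement is given by $s=w=0$.

\begin{lemma}
\label{coord}
The map $(q,v)\mapsto(s,w,M)$ is an embedding of $Y^*$ into $\mathbb R^2\times\mathcal G$. Its image consists of all solutions of {\rm(\ref{main})} with $s^2\leq T$ and $M\not\subset e^\perp$.
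\end{lemma}

\begin{proof}
Fix such a solution. Equip the oriented plane $M$ with the inner product $B=B_{s^2}$, and let $J$ be the corresponding rotation by $\pi/2$. For $(q,v)\in Y$ with $q\wedge v=M$ put $y=q/\sqrt{B(q)}$. Then
$$
\sqrt E\,Jy=\frac{B(q)v-B(q,v)q}{\sqrt{B(q)}} .
$$
By (\ref{s}), the point $(q,v)$ has the prescribed values of $s$ and $w$ if and only if
$$
\ell(y)=s,\qquad \ell(Jy)=w/\sqrt E .
$$
The squared $B$-norm of the functional $\ell$ on $M$ is $K/E>0$. So these two linear equations have a unique solution $y\in M$, and
$$
\frac KE\,B(y)=s^2+\frac{w^2}{E}.
$$
By (\ref{main}) this gives $B(y)=1$, as required. The vector $y$ determines $q=y/|y|$ and $v$, and all of them depend smoothly on $(s,w,M)$.
\end{proof}

We claim that in the new time $\tau$, defined by $dt=\beta\lambda\,d\tau$, the geodesic equations are
\begin{equation}
\label{eqs}
\dot s=w,\qquad \dot w=s\,\partial_uQ,\qquad \dot M=\tfrac12h(s)X_Q ,
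\end{equation}
where $X_Q$ is taken at the fixed value $u=s^2$. Indeed, let $V$ be the vector field (\ref{eqs}) on $\mathbb R^2\times\mathcal G$. It annihilates $w^2-Q$, so it is tangent to $Y^*$ at the points where $w\neq0$. Since $d\alpha=\omega+h\,dw\wedge ds$, at these points we have on $Y^*$
$$
d\alpha(V,\cdot)=\tfrac12h\,d_MQ+h\,(s\,\partial_uQ\,ds-w\,dw)=\tfrac12h\,d(Q-w^2)=0 .
$$
So $V$ is a multiple of the Reeb field, and by (\ref{sdot}) the factor is $\beta\lambda$. The set $w\neq0$ is dense, hence (\ref{eqs}) holds on all of $Y$.

In particular, the set $s=w=0$ is invariant, which means that $\Sigma$ is totally geodesic. The metric $g$ induces the round metric on $\Sigma$, so the geodesics lying in $\Sigma$ are closed and have length $2\pi$.

\begin{lemma}
\label{cross}
Along every orbit in $Y^*$ the function $s$ has zeros at arbitrarily large times, and all its zeros are simple.
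\end{lemma}

\begin{proof}
The zeros are simple because $\dot s=w$ and $(s,w)\neq(0,0)$.

Let us check that $\partial_uQ<0$ on the set $\{w=0\}\subset Y$. If $s=0$ at a point of this set, then $M\subset e^\perp$, so $K=0$ for all $u$ and $\partial_uQ=-E$. If $s\neq0$, write
$$
Q=uE\left(\frac{K}{uE}-1\right).
$$
The bracket vanishes at our point. The ratio $K/(uE)$ is the squared norm of $\ell$ on $M$ with respect to $C_u$, and it has negative derivative since $C'_u>0$. This proves the inequality. By compactness, $\partial_uQ\leq-\delta<0$ whenever $|w|$ is small enough.

Suppose that $s>0$ for all large $\tau$. There $\ddot s<0$ at each critical point of $s$, so $s$ is eventually monotone. Since $s$ and $\ddot s$ are bounded, $w=\dot s$ tends to zero. Hence $\ddot s\leq-\delta s$ for large $\tau$, and by Sturm comparison $s$ must vanish, which is a contradiction. The case $s<0$ is the same.
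\end{proof}

By Lemma \ref{coord} the formula
$$
\iota(s,w,M)=(-s,w,M)
$$
defines a smooth involution of $Y^*$ with the fixed set $s=0$. This is the hidden reflection. Since $h$ is odd, $\iota$ takes solutions of (\ref{eqs}) to solutions, reversing the time $\tau$.

Take any orbit in $Y^*$. By Lemma \ref{cross} it contains an arc $\Gamma$ from a point $z_0$ with $s=0$, $w>0$ to a point $z_1$ with $s=0$, $w<0$, such that $s>0$ inside $\Gamma$. Both ends are fixed by $\iota$. Therefore $\iota(\Gamma)$, traversed backwards, is an arc of an orbit going from $z_1$ to $z_0$ through the region $s<0$. Thus the orbit is closed, and these two arcs make up its least period.

It remains to find the length. Since $\iota$ preserves $M$, it rotates the frame $(q,v)$ in its plane by an angle $\theta:Y^*\to\mathbb R/2\pi\mathbb Z$:
$$
\iota(q,v)=(q\cos\theta+v\sin\theta,\,-q\sin\theta+v\cos\theta).
$$
Hence $\iota^*\alpha_0=\alpha_0+d\theta$. The form $h(s)w\,ds$ is invariant under $\iota$, so the length of the geodesic is
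$$
\int_\Gamma\alpha-\int_\Gamma\iota^*\alpha=-\int_\Gamma d\theta .
$$
There are no fixed points of $\iota$ inside $\Gamma$, so we can take $0<\theta<2\pi$ there. For $z\in\Gamma$ close to $z_0$ the point $\iota(z)$ is close to $z$, lies on the same great circle and has $s<0$. As $w>0$, the function $s$ increases along this circle, so $\iota(z)$ is slightly behind $z$. Thus $\theta\to2\pi$ at $z_0$. In the same way $\theta\to0$ at $z_1$, and the length is $2\pi$.

Finally, for small $h$ the geodesics, as maps $\mathbb R/2\pi\mathbb Z\to S^n$, are uniformly $C^1$-close to great circles and hence are embedded. Theorem \ref{closed} is proved.

\section{Curvature and isometries}

From now on $n\geq3$. In this section $B=C'_0$. Recall that $e$ is a {\it cyclic vector} of $B$ if $e,Be,\dots,B^ne$ span $\mathbb R^{n+1}$. This holds in the example (\ref{example}), since the numbers $a_i$ are distinct.

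\begin{theorem}
\label{asym}
Let $(C,h)$ be an admissible pair such that $h'(0)\neq0$ and $e$ is a cyclic vector of $C'_0$. Then the metric {\rm(\ref{g})} has trivial isometry group and is not conformally flat. For fixed $C$, different analytic functions $h$ with $h'(0)>0$ give non-isometric metrics.
\end{theorem}

The proof is based on the expansion of the curvature near the equator. Use the coordinates $(s,y)$, where $y\in\Sigma$ is constant along the gradient lines of $s$. Then
$$
g_0=N^2ds^2+\gamma_s,\qquad g=\lambda^2N^2ds^2+\gamma_s,\qquad N=|\nabla s|^{-1}.
$$
The second fundamental form of a level set is $\II=\partial_s\gamma_s/(2N)$ for $g_0$ and $\II/\lambda$ for $g$. We have $\II=O(s)$ and $\gamma_s=\gamma_0+O(s^2)$.

Introduce the notation
$$
\varepsilon=h'(0),\qquad m(y)=\sqrt{B(y)},\qquad b(y)=B(e,y),\qquad \zeta=b/m.
$$
By (\ref{grad}), along a gradient line $q=y+sme+O(s^2)$. Both $B_u(q)$ and $\beta$ are then equal to $m^2(1+2s\zeta)+O(s^2)$, and $|\beta\nabla s|^2=m^2+O(s^2)$. Therefore
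\begin{equation}
\label{exp}
N=m+2sb+O(s^2),\qquad \lambda=1+\varepsilon s-2\varepsilon s^2\zeta+O(s^3).
\end{equation}

Let $R^\circ$ be the curvature tensor of $g$ minus the tensor of constant curvature $1$ built from $g$. Let $\nu=\partial_s/(\lambda N)$ be the unit normal. Compare the Gauss and Codazzi equations for $g$ with those for $g_0$. The purely tangential components of $R^\circ$ are quadratic in $\II$ with the factor $1-\lambda^{-2}$. The components with one normal index are products of $\II$ and tangential derivatives of $\lambda^{-1}$. By (\ref{exp}) all of them are $O(s^3)$.

The remaining components form the tensor $S=R^\circ(\cdot,\nu,\nu,\cdot)$ on the level sets. Put
$$
\Lambda F=\operatorname{Hess}_{\gamma_s}F+F\gamma_s .
$$
The radial curvature equation for $g$ reads
$$
-\lambda N\,S=\partial_s(\II/\lambda)-\lambda N\,(\II/\lambda)^2+\Lambda(\lambda N),
$$
and for $g_0$ it gives $\partial_s\II=N\,\II^2-\Lambda N$. Combining the two equations, we get
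\begin{equation}
\label{S}
S=(\lambda^{-2}-1)\frac{\Lambda N}{N}+\frac{\partial_s\lambda}{\lambda^3N}\,\II-\frac{\Lambda(\lambda N)-\lambda\Lambda N}{\lambda N}.
\end{equation}

On $\Sigma$ the tensor $\Lambda F$ is the Euclidean Hessian of the extension of $F$ which is homogeneous of degree one. So $\Lambda b=0$ and $\Lambda m=m\Theta$ there, where
$$
\Theta(\xi,\xi)=\frac{B(y)B(\xi)-B(y,\xi)^2}{B(y)^2},\qquad \xi\in T_y\Sigma .
$$
The form $\Theta$ is positive definite. If $B_\Sigma$ denotes the restriction of the form $B$ to $e^\perp$, then
\begin{equation}
\label{det}
\det\Theta=m^{-2n}\det B_\Sigma .
\end{equation}
It follows that $\Lambda N=m\Theta+O(s^2)$ and $\II=-sm\Theta+O(s^3)$. Modulo $O(s^3)$, the three terms in (\ref{S}) are $\Theta$ multiplied respectively by
$$
-2\varepsilon s+(8\varepsilon\zeta+3\varepsilon^2)s^2,\qquad -\varepsilon s+(6\varepsilon\zeta+3\varepsilon^2)s^2,\qquad -2\varepsilon\zeta s^2 .
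$$
Thus
\begin{equation}
\label{S2}
S=\left(-3\varepsilon s+(12\varepsilon\zeta+6\varepsilon^2)s^2\right)\Theta+O(s^3).
\end{equation}

The scalar curvature of $g$ is $\Scal=n(n-1)+2\tr S+O(s^3)$. Consider the geodesic of $g$ leaving $y\in\Sigma$ in the direction $\nu$, with the arc length $r$. Along it $y$ changes by $O(r^2)$ and, by (\ref{exp}),
$$
r=m\left(s+(\zeta+\varepsilon/2)s^2\right)+O(s^3).
$$
Hence along this geodesic
\begin{equation}
\label{scal}
\Scal=n(n-1)+\left(-6\varepsilon\,\frac rm+(30\varepsilon\zeta+15\varepsilon^2)\frac{r^2}{m^2}\right)\tr\Theta+O(r^3).
\end{equation}

\begin{lemma}
\label{iso}
Let $\psi$ be an isometry between the metrics given by admissible pairs $(C,h)$ and $(C,\tilde h)$ with $h'(0)\tilde h'(0)>0$. Then $h'(0)=\tilde h'(0)$, and $\psi$ preserves $\Sigma$ and each of its sides. On $\Sigma$ it coincides with an orthogonal map which fixes $e$ and commutes with $B$.
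\end{lemma}

\begin{proof}
The hypersurface $\psi(\Sigma)$ is closed and totally geodesic, so it meets $\Sigma$ by Theorem \ref{closed}. The scalar curvature equals $n(n-1)$ on it. By (\ref{scal}), in a neighbourhood of $\Sigma$ this value is taken only on $\Sigma$. So $\psi(\Sigma)\cap\Sigma$ is open and closed in $\psi(\Sigma)$, and $\psi(\Sigma)=\Sigma$. The sign of $\Scal-n(n-1)$ shows that the sides are preserved.

Since $\Sigma$ is round, $\psi|_\Sigma$ extends to an orthogonal map $\psi_0$ fixing $e$. By (\ref{S2}) the normal derivative of $S$ on $\Sigma$ is $-3\varepsilon\Theta/m$. Taking determinants and using (\ref{det}), we get
$$
\varepsilon^{n-1}m^{1-3n}=\tilde\varepsilon^{\,n-1}(m\circ\psi_0)^{1-3n},\qquad \tilde\varepsilon=\tilde h'(0).
$$
Integration over $\Sigma$ gives $\varepsilon=\tilde\varepsilon$, so $\psi_0$ preserves $m$ and $\Theta$. By the coefficient of $r^2$ in (\ref{scal}) it preserves $\zeta$, and hence $b$. Therefore it preserves the form $B$.
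\end{proof}

Now let $e$ be cyclic. The map $\psi_0$ fixes all the vectors $B^ke$, so it is the identity. For $\tilde h=h$ this means that $\psi$ fixes $\Sigma$ pointwise and preserves $\nu$, so $\psi$ is the identity.

Suppose next that $\tilde h\neq h$ are analytic, $h'(0)>0$, $\tilde h'(0)>0$, and an isometry $\psi$ exists. Then $\tilde h-h=\kappa s^j+\dots$ with $\kappa\neq0$ and $j\geq3$. We have $\tilde\lambda-\lambda=\kappa s^j+O(s^{j+1})$, and (\ref{S}) gives
$$
\tilde S-S=-(j+2)\kappa s^j\,\Theta+O(s^{j+1}).
$$
The tangential components of $R^\circ$ change by $O(s^{j+2})$, and the normal geodesics from $\Sigma$ change by $O(r^{j+1})$. So the two scalar curvatures along the corresponding normal geodesics differ at the order $r^j$. This is impossible, since $\psi$ is the identity on $\Sigma$.

Finally, suppose that $g$ is conformally flat. Then its Schouten tensor satisfies the Codazzi equation, and so does the tensor
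$$
A=\operatorname{Ric}-\frac{\Scal}{2(n-1)}\,g-\frac{n-2}{2}\,g .
$$
It vanishes on $\Sigma$, so for $\xi,\eta$ tangent to $\Sigma$ we have
$$
0=(\nabla_\xi A)(\nu,\eta)=(\nabla_\nu A)(\xi,\eta)=-\frac{3\varepsilon}{m}\left(\Theta-\frac{\tr\Theta}{n-1}\,\gamma_0\right)(\xi,\eta),
$$
where $\nabla$ is here the connection of $g$. Let $b_1,\dots,b_n$ be the eigenvalues of $B_\Sigma$. At the $i$-th eigenvector the form $\Theta$ has the eigenvalues $b_k/b_i$, $k\neq i$, which must therefore coincide. Since $n\geq3$ and $i$ is arbitrary, $B_\Sigma$ is scalar. But then the span of $e$ and $Be$ is invariant under $B$, and $e$ is not cyclic. This completes the proof of Theorem \ref{asym}.

\section{Conformal version}

To obtain conformal deformations we take round, but not concentric, spheres as the quadrics. Let $c(u)$, $0\leq u\leq2$, be a smooth curve of unit vectors with $c(0)=e$ and $|c'|<1$. Put
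\begin{equation}
\label{spheres}
C_u(q)=u|q|^2+\ell(q)^2-(c(u),q)^2 .
\end{equation}
Since $c'\perp c$, we have $C'_u(q)=|q|^2-2(c,q)(c',q)>0$, so (\ref{C}) holds with $T=2$.

The coordinate $u$ satisfies $(c(u),q)^2=u$, so $u\leq1$. For $u>0$ we have $|(c(u),q)-\ell(q)|<u\leq\sqrt u$, so $(c(u),q)$ and $\ell(q)$ have the same sign. Thus
\begin{equation}
\label{sc}
s=(c(s^2),q),\qquad \beta\,\nabla s=c-(c,q)q,
\end{equation}
where the second formula follows by differentiating the first one.

\begin{theorem}
\label{conf}
Let $c$ be as above, let $h$ be a smooth odd function and let
\begin{equation}
\label{f}
f(q)=\int_0^{s(q)}h(\sigma)\,(c(\sigma^2),q)\,d\sigma .
\end{equation}
Then there is a family of Zoll metrics $e^{2\rho_\varepsilon}g_0$ on $S^n$ with $\rho_\varepsilon=\varepsilon f+O(\varepsilon^2)$, which are analytic if $c$ and $h$ are analytic. There are analytic $c$ and $h$ for which these metrics have trivial isometry group for all small $\varepsilon\neq0$.
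\end{theorem}

Indeed, let $g$ be the metric given by the pair $(C,\varepsilon h)$. For $a\in\mathbb R^{n+1}$ the vector field $Z_a(q)=a-(a,q)q$ is conformal, with $\nabla Z_a=-(a,q)\,\mathrm{Id}$. Define a path $\phi_\sigma$ in the M\"obius group by
$$
\partial_\sigma\phi_\sigma=d\phi_\sigma\big(\varepsilon h(\sigma)Z_{c(\sigma^2)}\big),\qquad \phi_0=\mathrm{id},
$$
and put $\Phi(q)=\phi_{s(q)}(q)$. By (\ref{sc}),
$$
d\Phi=d\phi_s\circ P .
$$
So $\Phi$ is a local, and hence a global, diffeomorphism of $S^n$. Moreover, $g=\Phi^*(e^{2\rho_\varepsilon}g_0)$, where $e^{-\rho_\varepsilon(\Phi(q))}$ is the dilation factor of $\phi_{s(q)}$ at $q$. This factor is $1-\varepsilon f(q)+O(\varepsilon^2)$, so the first claim follows from Theorem \ref{closed}.

For the second claim choose an orthonormal basis $e_1,\dots,e_n$ of $e^\perp$ and a small $\delta>0$. Let $h(s)=s$, and let $c(u)$ be the unit vector in the direction of
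$$
e+\delta\,(ue_1+u^2e_2+\dots+u^ne_n).
$$
An isometry of $e^{2\rho_\varepsilon}g_0$ is a M\"obius transformation. Since $\Phi$ is the identity on $\Sigma$, Lemma \ref{iso} shows that it preserves $\Sigma$, the round metric on $\Sigma$ and the two sides. So it belongs to the group $O(n)$ of orthogonal maps fixing $e$, and it preserves $\rho_\varepsilon$.

Every non-trivial subgroup of $O(n)$ contains an element at distance at least $1$ from the identity in the operator norm. If the isometry groups were non-trivial for a sequence $\varepsilon\to0$, we would get in the limit a non-trivial element of $O(n)$ preserving $f$.

Let us show that there is no such element. For small $\ell$ regard $s$ and $f$ as functions of the independent variables $\ell$ and $q_j=(e_j,q)$. From (\ref{sc}) and (\ref{f}) we find
$$
\frac{\partial s}{\partial q_j}=\delta\ell^{2j}+O(\ell^{2j+1}),\qquad
\frac{\partial f}{\partial q_j}=\delta\Big(1+\frac1{2j+2}\Big)\ell^{2j+2}+O(\ell^{2j+3}).
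$$
Substitute $q_j=\sqrt{1-\ell^2}\,y_j$ with $y\in\Sigma$. Then the coefficient of $\ell^{2j+2}$ in $f$ is a non-zero multiple of $y_j$ plus a function of $y_1,\dots,y_{j-1}$. By induction, an element of $O(n)$ preserving $f$ preserves all $y_j$. This proves Theorem \ref{conf}.

\section{Polynomial integrals}

Fix $T=2$. Consider the Fr\'echet space of pairs $(C,h)$ of entire functions, real on the real axis, with $C_0=0$ and $h$ odd. The admissible pairs form an open subset $\mathcal U$. It is connected, since $h$ can be contracted to zero and the conditions (\ref{C}) are convex.

\begin{theorem}
\label{noint}
For all pairs in a dense $G_\delta$ subset of $\mathcal U$ the analytic metric {\rm(\ref{g})} has trivial isometry group and is not conformally flat, and every integral of its geodesic flow which is polynomial in momenta is a polynomial in the Hamiltonian.
\end{theorem}

The absence of polynomial integrals for generic metrics was proved by Kruglikov and Matveev \cite{KM}, but their result says nothing about such special metrics as ours.

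We first construct one {\it smooth} admissible pair with no non-trivial polynomial integrals. Choose unit vectors $c_1,\dots,c_k$ close to $e$ such that the matrices $c_j\otimes c_j$ span all symmetric matrices, and numbers
$$
0<s_1<t_1<s_2<\dots<s_k<t_k<1 .
$$
Take $C$ of the form (\ref{spheres}) with $c(u)=c_j$ for $s_j^2\leq u\leq t_j^2$. Take a small smooth odd function $h$ which is positive on the intervals $(s_j,t_j)$ and vanishes at all other $s\geq0$.

Let $F$ be a polynomial integral. The bands $s_j\leq s\leq t_j$ cut the upper hemisphere into connected zones where $g=g_0$. We number these zones $0,\dots,k$, starting from the equator. On a connected open subset of the round sphere every Killing tensor is a polynomial in the Killing vectors \cite{Th}. So the restriction of $F$ to $Y$ over the $j$-th zone is a polynomial $F_j(M)$.

Let $a=a_j(M)$ be the length of the projection of $c_j$ to the plane $M$. In the $j$-th band $Q=a^2-u$, and the equations (\ref{eqs}) become
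$$
\dot s=w,\qquad \dot w=-s,\qquad \dot M=\tfrac12h(s)X_{a^2}.
$$
Take any $M$ with $s_j<a<t_j$. The geodesic entering the band from below with this value of $M$ turns at $s=a$ and returns to the same zone. Meanwhile $M$ is moved by the flow of $X_{a^2}$ for the time
$$
\vartheta(a)=\int_{s_j}^a\frac{h(s)\,ds}{\sqrt{a^2-s^2}}>0 .
$$
The value of $F_{j-1}$ does not change, so by Taylor's formula $X_{a^2}F_{j-1}=O(\vartheta(a))$. But $\vartheta$ vanishes to infinite order at $a=s_j$, while $X_{a^2}F_{j-1}$ is analytic on $\mathcal G$. Hence $X_{a^2}F_{j-1}\equiv0$.

The geodesics with $a>t_j$ cross the band, and $M$ is again moved by the flow of $X_{a^2}$. Therefore $F_j=F_{j-1}$ on an open subset of $\mathcal G$, and so everywhere. By induction $F_0$ is annihilated by all the fields $X_{a_j^2}$.

By the choice of $c_j$, the linear span of the functions $a_j^2$ contains all entries of the orthogonal projector onto $M$. Their differentials thus span every cotangent space of $\mathcal G$, and $F_0$ is constant. Every geodesic meets the equator, so $F$ is constant on $Y$. Applying this to the homogeneous components of $F$, we see that $F$ is a polynomial in the Hamiltonian $\mathcal H$.

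We now pass to analytic pairs. Homogeneous integrals of degree $d$ form the kernel of the first order operator $F\mapsto\{\mathcal H,F\}$ on symmetric tensors of rank $d$. Its symbol is injective. So, as an operator from $W^{1,2}$ to $L^2$, it has finite-dimensional kernel and closed range, and it depends continuously on the metric in the $C^1$ norm. The standard finite-dimensional reduction then gives two facts. The dimension of the kernel is upper semicontinuous in the metric. On any segment in $\mathcal U$, where the operator depends analytically on the parameter, this dimension takes its minimal value outside a finite set.

Let $\mathcal U_d\subset\mathcal U$ be the set of pairs for which the kernel is spanned by $\mathcal H^{d/2}$ if $d$ is even, and is zero if $d$ is odd. By the first fact $\mathcal U_d$ is open. It is also non-empty, since it contains good polynomial approximations of the smooth pair constructed above.

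Let $\mathcal Z$ be the interior of $\mathcal U\setminus\mathcal U_d$. By the second fact, any convex open subset of $\mathcal U$ which meets $\mathcal Z$ is contained in $\mathcal Z$. So $\mathcal Z$ is open and closed in the connected set $\mathcal U$ and is not the whole of it. Hence it is empty, and $\mathcal U_d$ is dense.

The assumptions of Theorem \ref{asym} also define an open dense subset of $\mathcal U$. Theorem \ref{noint} now follows from the Baire theorem.

\section{Concluding remarks}

The metrics (\ref{g}) depend on finitely many functions of one variable, while on $S^2$ the general Zoll metric depends on a function of two variables. We do not claim to have classified the Zoll metrics close to the round one for $n\geq3$. In particular, we do not know whether there are odd functions tangent to conformal Zoll deformations other than those of the form (\ref{f}), up to adding linear functions and passing to limits.

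Bolsinov, Matveev, Miranda and Tabachnikov \cite{BMMT} asked whether $S^n$, $n>2$, carries a non-conformally flat metric which is maximally superintegrable with polynomial integrals. Our results do not answer this question. Theorems \ref{closed} and \ref{asym} show that periodicity of an analytic geodesic flow does not force conformal flatness. By Theorem \ref{noint}, however, a superintegrable metric in our family would have to be exceptional. For the recent description of such exceptional metrics of revolution on $S^2$ with a cubic integral we refer to Dullin et al \cite{DMPS}.

\end{document}
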